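\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\numberwithin{equation}{section}
\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\Hs}{\mathcal H}
\newcommand{\Bog}{\mathcal B}
\newcommand{\Lin}{\mathcal D}
\newcommand{\tor}{\mathfrak t}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\bc}{\mathbf c}
\newcommand{\sA}{\mathsf A}
\newcommand{\sa}{\mathsf a}

\title{Wall-crossing for Dirac operators on the moduli spaces of monopoles}
\author{Claude}
\date{Autonomous unpublished manuscript}

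\begin{document}

\begin{abstract}
We study the Dirac operator twisted by a tri-holomorphic Killing field on the centred moduli spaces of monopoles over $\RR^3$, for any compact simple group, any regular mass, and any magnetic and electric charge. We prove that its $L^2$ kernel lies in the middle Dolbeault degree, determine exactly when the operator is Fredholm, and compute the kernel whenever it is. The answer is the one given by the Kontsevich--Soibelman wall-crossing formula, as conjectured by Moore, Royston and Van den Bleeken.\\
\textit{Keywords}: Monopoles, hyper-K\"ahler metrics, index theory, wall-crossing
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background and overview}

The moduli spaces of framed monopoles over $\RR^3$ carry natural hyper-K\"ahler metrics. This is classical for $\SU(2)$ \cite{AH88}, and Mendizabal has constructed them for general groups, masses and charges \cite{Men24}. Much of the interest in these metrics comes from supersymmetric gauge theory, where $L^2$ solutions of elliptic equations on the moduli spaces represent bound states of monopoles. With $N=4$ supersymmetry these are the harmonic forms of Sen's conjecture \cite{Sen94}. In the pure $N=2$ theory they are zero modes of the Dirac operator twisted by a tri-holomorphic Killing field \cite{GKPY00}. This field depends on an element $Y$ of a Cartan subalgebra, and the kernel jumps as $Y$ varies.

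Moore, Royston and Van den Bleeken made precise conjectures about these operators, for every simple group with maximal symmetry breaking \cite{MRV15}. Firstly, the kernel should consist of primitive forms of middle Dolbeault degree. This is their generalisation of Sen's conjecture, and is the geometric form of the no-exotics conjecture of \cite{GMN13}. Secondly, the operator should cease to be Fredholm on walls where a bound state can decay, and there the kernel should jump according to the formula of Kontsevich and Soibelman \cite{KS08}.

The evidence so far comes from explicit metrics. Two monopoles of different types lead to Taub--NUT space, where the zero modes are known \cite{Pop78,GKPY00}. Stern and Yi computed the index for any number of $\SU(n)$-monopoles of pairwise different types \cite{SY00}. Brennan, Moore and Royston recovered the two-body wall-crossing formula from the metric for well-separated monopoles \cite{BMR18}. There are also physical derivations of wall-crossing from the mechanics of point particles \cite{MPS11,KPWY11}, and arguments for the absence of exotics in algebraic models of the spectrum \cite{CDMMS14,DS18}, but these do not concern the operators on the monopole moduli spaces. To our knowledge, the index has not been computed for any charge which combines interacting monopoles of different types with two of the same type.

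Our aim is to compute it for all groups and charges, without a formula for the metric. We add to the Dirac operator a bounded term which confines the monopoles to an axis and holds each bound state at a height determined by its charge. The indices of these confined operators are locally constant in $Y$. They are also multiplicative when the axis is stretched, and the two facts together give the wall-crossing formula. A vanishing theorem at $Y=0$ reduces the initial data to a family of power series attached to $\SU(2)$, and a second vanishing theorem, for $\SU(3)$ and large $Y$, forces each of these to be the quantum dilogarithm.

Several ingredients have precedents. The picture of particles sorted along a line by a varying phase is familiar in physics \cite{CV09}, and the term which confines them to the axis is related to Braverman's deformation \cite{Bra02}. The absence of exotics follows from the argument of Gromov and Jost--Zuo, as used by Hitchin for harmonic forms \cite{Hit00}. The geometric input is that the moduli space looks at infinity like a product of moduli spaces of lower charge. For $\SU(2)$ this goes back to Taubes \cite{Tau85,AH88}, and finer descriptions are given in \cite{Bie08,FKS18}. We prove the version we need for general groups, using the methods of \cite{JT80,Tau81} and the dimension formula of \cite{Men24}.

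The operators are defined in Section~\ref{sec-setup}, and the geometry at infinity is described in Section~\ref{sec-clusters}. Section~\ref{sec-kernel} locates the walls and proves the vanishing theorems, and Section~\ref{sec-wc} computes the kernels.

To state the result, fix a regular mass $\mu\in\tor$, with simple roots $\alpha_i$. A \emph{charge} is a pair $\gamma=(\kappa,n)$, where $\kappa=\sum k_i\alpha_i^\vee\neq0$ has integer coefficients $k_i\geq0$ and $n$ is in the root lattice. We put $|\kappa|=\sum k_i$, and define a \emph{slope} and a pairing by
\[
\nu_Y(\gamma)=\frac{n(\mu)+(\kappa,Y)}{(\kappa,\mu)},\qquad
\langle\gamma,\gamma'\rangle=n'(\kappa)-n(\kappa').
\]
The \emph{simple dyons} are the charges $\gamma_{i,l}=(\alpha_i^\vee,l\alpha_i)$, with $l\in\ZZ$. Two of them with the same slope $\nu_0$ pair to zero. We introduce symbols $X_\gamma$ and a series $E$ by
\[
X_\gamma X_{\gamma'}=y^{\langle\gamma,\gamma'\rangle}X_{\gamma+\gamma'},\qquad
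E(X)=\sum_{k\geq0}\frac{y^{k^2}X^k}{(1-y^2)(1-y^4)\cdots(1-y^{2k})}.
\]
Lastly, $D_\gamma(Y)$ is the twisted Dirac operator on the centred moduli space of magnetic charge $\kappa$, acting on spinors of electric charge $n$ (Definition~\ref{def-operator}). Rotations of $\RR^3$ make its $L^2$ kernel $\Hs_\gamma(Y)$ a representation of $\SU(2)$.

\begin{theorem*}
Let $G$ be a compact, simply connected, simple Lie group, let $\mu\in\tor$ be regular, let $Y\in\tor$, and let $\gamma=(\kappa,n)$ be any charge.
\begin{enumerate}
\item Every element of $\Hs_\gamma(Y)$ is a primitive form of type $(0,|\kappa|-1)$.
\item The operator $D_\gamma(Y)$ fails to be Fredholm if and only if $\gamma$ is a sum of two or more charges $\gamma_a$ with $\nu_Y(\gamma_a)=\nu_Y(\gamma)$ and $\Hs_{\gamma_a}(Y)\neq0$.
\item Choose $s_0\geq|\nu_0(\gamma)|+2|\kappa|\max_i|\alpha_i(Y)|/\alpha_i(\mu)$, and define rational functions $\Omega(\gamma')$ of $y$ by
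\begin{equation}\label{eq-main}
\prod_{|\nu_0(\gamma_{i,l})|\leq s_0}E(X_{\gamma_{i,l}})
=\prod_{s\in\RR}\Bigl(1+\sum_{\nu_Y(\gamma')=s}\frac{\Omega(\gamma')}{y^{-1}-y}X_{\gamma'}\Bigr),
\end{equation}
where $\nu_0(\gamma_{i,l})$ and $s$ increase from left to right. If $D_\gamma(Y)$ is Fredholm, then the character of $\Hs_\gamma(Y)$ at $\operatorname{diag}(y,y^{-1})$ is $\Omega(\gamma)$.
\end{enumerate}
\end{theorem*}

The operator is Fredholm for $Y$ outside a locally finite union of hyperplanes if $\kappa$ is primitive, and also if $\gamma$ is primitive and the $\alpha_i(\mu)$ are rationally independent.

Two parts of the conjectures in \cite{MRV15} are not proved here. We do not treat singular monopoles. Also, when $D_\gamma(Y)$ is not Fredholm, as happens for proper multiples of a charge with non-zero kernel, we prove (1) and a vanishing criterion but do not compute the kernel in general. Part (3) does not depend on knowing these kernels.

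\subsection{Notation}

We fix an invariant inner product $(\cdot,\cdot)$ on the Lie algebra of $G$, and $T$ is the maximal torus with Lie algebra $\tor$. Roots are real, so $H\in\tor$ acts on a root space as $i\alpha(H)$. We write $\kappa>0$ when $\kappa\neq0$ and all $k_i\geq0$. Norms without a subscript are $L^2$ norms, and on $\RR^3$ we use the measure $dx/2\pi$. The space $H^1$ consists of $L^2$ sections with covariant derivative in $L^2$. The symbol $\#$ denotes bilinear expressions built from the Lie bracket, $\cl$ is Clifford multiplication, with $\cl(v)^2=-|v|^2$, and $\partial_\theta=x_1\partial_2-x_2\partial_1$.

\section{Monopoles and Dirac operators}\label{sec-setup}

We first recall the moduli spaces and their symmetries. We then separate the centre of mass and define the operators.

\subsection{The moduli space}

We view a pair $(A,\Phi)$ as the $x_0$-invariant connection $M=A-\Phi\,dx_0$ on $\RR^4$. The Bogomolny equation $\Bog(M)=\star F_A-d_A\Phi=0$ says that $M$ is an instanton. The linearised operator $\Lin_M=(d\Bog)_M\oplus d_M^*$ satisfies
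\begin{equation}\label{eq-weitz}
\Lin_M\Lin_M^*=\nabla_M^*\nabla_M+\Bog(M)\#,\qquad
\Lin_M^*\Lin_M=\nabla_M^*\nabla_M+F_M\#.
\end{equation}

Let $M_\kappa$ be the model pair of \cite{Men24}. Outside the unit ball it is the Abelian monopole with Higgs field $\mu-\kappa/2|x|$, and there we write $m^\perp$ for the component of a section $m$ orthogonal to $\tor$. We call a smooth pair $M_\kappa+m$ \emph{tame} if, for all $l$, we have $\nabla^lm=O(|x|^{-2-l})$ and $\nabla^l m^\perp$ decays faster than any power.

We use the following results of \cite[Sections 3--5]{Men24}. There is a configuration space $\mathscr C_\kappa\subset M_\kappa+H^1$, containing the tame pairs, and a group $\mathscr G_\kappa$ of gauge transformations tending to the identity. Both are modelled on weighted Sobolev spaces in which compactly supported sections are dense, and $d_M^*d_M$ is invertible on the Lie algebra of $\mathscr G_\kappa$. Every monopole in $\mathscr C_\kappa$ is equivalent to a tame one. The quotient $\M_\kappa=\Bog^{-1}(0)/\mathscr G_\kappa$ is either empty or a hyper-K\"ahler manifold of dimension $4|\kappa|$. Its tangent space is $\ker\Lin_M$, its metric $g$ is the $L^2$ product, and its complex structures $I_1,I_2,I_3$ act pointwise.

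For a monopole $M$, let $\phi(x)$ be the conjugate of $\Phi(x)$ in the closed positive Weyl chamber. It is a $1$-Lipschitz function of $\Phi(x)$.

\begin{lemma}\label{lem-positive}
If $\M_\kappa\neq\emptyset$, then all $k_i\geq0$. If $\kappa=k\alpha_i^\vee$, then $\M_\kappa$ is the moduli space of charge $k$ monopoles for the subgroup $\SU(2)$ of the root $\alpha_i$, and $T$ acts on it through $\alpha_i$.
\end{lemma}
\begin{proof}
Let $H\in\tor$ be dual to the $j$-th fundamental weight. Then $(H,\phi)$ is a convex invariant function of $\Phi$, and $\nabla_A^*\nabla_A\Phi=0$, so $(H,\phi)$ is subharmonic. It equals $(H,\mu)-k_j/2|x|+O(|x|^{-2})$. Hence $k_j\geq0$, and the function is constant if $k_j=0$.

Near infinity, in a gauge with $\Phi=\phi$, we have $\Delta(H,\phi)=\sum_{\alpha>0}\alpha(H)\alpha(\phi)|A_\alpha|^2$, where $A_\alpha$ are the root components of $A$. So $k_j=0$ implies $d_MH=0$ there. Monopoles are real analytic in suitable gauges, so $H$ extends to a parallel section over $\RR^3$. If this holds for all $j\neq i$, the monopole reduces to the Lie algebra $\mathfrak{su}(2)\oplus\ker\alpha_i$. Its Abelian part has finite energy and is therefore trivial.
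\end{proof}

\subsection{Symmetries}

Let $\Pi$ be the $L^2$ projection onto the tangent space. It annihilates $d_Mu$ whenever $u\in L^6$ and $d_Mu\in L^2$. For a bounded continuous map $V\colon\RR^3\to\RR^4$ we define a continuous vector field on $\M_\kappa$ by
\[
W_V=\Pi(\iota_VF_M).
\]
Since $M$ is an instanton, $(\iota_VF_M,\iota_{V'}F_M)=(V\cdot V')|d_A\Phi|^2$ pointwise. Stokes' theorem gives $\|d_A\Phi\|^2=(\kappa,\mu)$, so
\begin{equation}\label{eq-W-bound}
|W_V|\leq(\kappa,\mu)^{1/2}\sup|V|.
\end{equation}

The torus $T$ acts by changing the framing, with tri-holomorphic Killing fields $\xi_H=\Pi\,d_M(\chi H)$, where $\chi$ is a cutoff equal to $1$ near infinity. Put $\tau_l=W_{\partial_l}=\iota_{\partial_l}F_M$ for $l=0,\dots,3$. Then $\tau_0=\xi_\mu$, and $\tau_l=\pm I_l\tau_0$, for $l\geq1$, generate the translations. All four are tri-holomorphic and Killing. So $I_1\nabla\tau_0$ is both symmetric and skew, and the $\tau_l$ are parallel. Stokes' theorem gives $g(\tau_0,\xi_H)=(\kappa,H)$.

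The Abelian model is homogeneous under the double cover $\SU(2)$ of the rotation group. Hence $\SU(2)$ acts isometrically on $\M_\kappa$, commuting with $T$ and rotating the complex structures. Rotation about the $x_3$-axis is generated by
\begin{equation}\label{eq-R}
R=\Pi(\iota_{\partial_\theta}F_M+d_Mu),\qquad u=-\frac{\chi}{2}\,\frac{x_3}{|x|}\,\kappa.
\end{equation}
Indeed, this $u$ makes the expression in brackets vanish near infinity for the model.

For $l=1,2,3$, the functions $g(\xi_H,\tau_l)$ are locally constant and transform as a vector, so they vanish. The forms $\tau_l^\flat$ are exact, since for example $\tau_1^\flat=\pm\mathcal L_R\tau_2^\flat=\pm d\,g(R,\tau_2)$. Averaging their primitives over $\SU(2)$ gives an equivariant centre of mass $\bar x\colon\M_\kappa\to\RR^3$ and an isometric splitting
\[
\M_\kappa=\RR^3\times\N_\kappa,\qquad\N_\kappa=\bar x^{-1}(0).
\]
The parallel distribution $\tau_0^\perp$ foliates $\N_\kappa$ by hyper-K\"ahler leaves of dimension $4(|\kappa|-1)$.

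\subsection{The operators}

Let $S=\Lambda^{0,*}$ be the spinor bundle of $\M_\kappa$ and $S^0$ that of the leaves. We grade each of them so that the middle degree is even, a convention which is compatible with products. Let $D$ be the Dirac operator of $\M_\kappa$ and put
\[
D_Y=D+i\cl(\xi_Y).
\]
A Killing field $\xi$ acts on spinors by $\mathcal L_\xi=\nabla_\xi-\frac14\cl(d\xi^\flat)$. A spinor has \emph{weight $n$} if $\mathcal L_{\xi_H}u=in(H)u$ for all $H$, and \emph{weight $(n,w)$} if moreover $\mathcal L_Ru=iwu$, where $w\in\frac12\ZZ$.

\begin{definition}\label{def-operator}
For a charge $\gamma=(\kappa,n)$, the operator $D_\gamma=D_\gamma(Y)$ is the leafwise Dirac operator of the connection $\nabla+i\xi_Y^\flat$, acting on the elements of weight $n$ in $L^2(\N_\kappa,S^0)$. Its kernel is $\Hs_\gamma(Y)$. We call $\gamma$ \emph{occupied} if $\Hs_\gamma(Y)\neq0$.
\end{definition}

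On these spinors the derivative along $\tau_0$ is a scalar, so the usual elliptic estimates hold. In \cite{MRV15} the space $\N_\kappa$ is written as $(\RR\times\M_0)/\ZZ$, where $\M_0$ is the strongly centred moduli space. Restriction to $\M_0$ identifies $\Hs_\gamma(Y)$ with the space of internal BPS states defined there.

In weight $n$ we have $D_Y=D_{\RR^3}+i\nu_Y(\gamma)\cl(\tau_0)+D_\gamma$. The three terms anticommute, so
\begin{equation}\label{eq-split}
D_Y^2=D_{\RR^3}^2+(\kappa,\mu)\,\nu_Y(\gamma)^2+D_\gamma^2.
\end{equation}
Replacing $Y$ by $Y-s\mu$ lowers all slopes by $s$ and does not change $D_\gamma$. For $\kappa=\alpha_i^\vee$ the space $\N_\kappa$ is a circle, and $\Hs_{\gamma_{i,l}}(Y)=\CC$ for all $l$ and $Y$.

We will see in Corollary~\ref{cor-distance} that $\M_\kappa$ is complete. Since it is Ricci-flat, $\|Du\|=\|\nabla u\|$, and $D+i\cl(U)$ is self-adjoint with domain $H^1$ for every bounded vector field $U$.

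\section{Clusters}\label{sec-clusters}

We now show that any sequence of monopoles breaks into clusters, and that along such a sequence the moduli space converges to the product of the moduli spaces of the clusters.

\subsection{Normal forms}

A \emph{configuration} $\bc$ consists of points $c_1,\dots,c_r\in\RR^3$, at mutual distance at least $10$, labelled by elements $\kappa_a$ of the coroot lattice with sum $\kappa$. We put $\rho=1+\operatorname{dist}(\cdot,\bc)$, and take $\chi$ to be $0$ within distance $2$ of $\bc$ and $1$ beyond distance $3$. Consider the Abelian monopole with Higgs field
\[
\phi^{\bc}=\mu-\sum_a\frac{\kappa_a}{2|x-c_a|}.
\]
On the largest ball about $c_a$ containing no other centre, let $b_a$ be the field of the other centres, in radial gauge. Replacing the Abelian monopole there by $M_{\kappa_a}(\cdot-c_a)+\chi b_a$ gives a smooth pair $M^{\bc}$. We fix an identification of its bundle with that of $M_\kappa$ which makes it tame and respects the reductions to $T$ near infinity.

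A sequence $\bc_j$ is \emph{separating} if its labels are fixed and its mutual distances tend to infinity. We allow $r=1$. In that situation $M^{\bc_j}(\cdot+c_{j,a})\to M_{\kappa_a}$ for each $a$. We say that pairs $M^{\bc_j}+m_j$ are in \emph{normal form} if, with constants independent of $j$,
\begin{equation}\label{eq-normal}
|\nabla^lm_j|\leq C_l\,\rho^{-2-l},\qquad|\nabla^lm_j^\perp|\leq C_l\,e^{-\rho/C_l}\qquad(l\geq0).
\end{equation}

A \emph{weak gauge transformation} is one satisfying $\nabla_{M_\kappa}\sigma\in L^2$ and $\sigma-1\in L^6$, in a faithful matrix representation. These form a group acting isometrically on $M_\kappa+L^2$. If $\sigma$ relates two tame pairs, then the equation $\nabla_{M_\kappa}\sigma=\sigma m-m'\sigma$ shows that $\sigma\in\mathscr G_\kappa$. A \emph{representative} of $p\in\M_\kappa$ will mean any element of the weak gauge orbit of a tame monopole in $p$.

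The \emph{core} of a monopole is the set
\[
K=\{x:|\phi-\mu|+|F_M|+|\nabla_AF_M|\geq\epsilon_0\},
\]
where $\epsilon_0>0$ is small and depends only on $G$ and $\mu$.

\begin{proposition}\label{pro-compact}
Let $M_j\in M_\kappa+H^1$ be smooth monopoles, with $\kappa\neq0$. After passing to a subsequence, the cores are at bounded Hausdorff distance from sets $\{c_{j,1},\dots,c_{j,r}\}$ whose mutual distances tend to infinity. For any such sets, after passing to a further subsequence, there are labels $\kappa_a>0$ and weak gauge transformations which put $M_j$ in normal form $M^{\bc_j}+m_j$. Moreover, each $m_j(\cdot+c_{j,a})$ converges smoothly on compact sets to some $m_a$, and $M_{\kappa_a}+m_a$ is a tame monopole.
\end{proposition}
\begin{proof}
By Stokes' theorem and density, $\|d_A\Phi\|^2=(\kappa,\mu)$. Since $\phi-\mu\in L^6$ and $|d\phi|\leq|d_A\Phi|$, the norm $\|\phi-\mu\|_{L^6}$ is uniformly bounded. The function $|\Phi|$ is subharmonic, so $|\Phi|\leq|\mu|$. The energy of $M_j$ in a ball of radius $t$ in $\RR^4$ is $O(t)$, so the small energy estimates for instantons \cite[Section 2.3]{DK90} bound $F_{M_j}$ and all its derivatives uniformly. A unit ball about a point of the core therefore contributes a definite amount to $\|F_{M_j}\|^2+\|\phi-\mu\|_{L^6}^6$. So the cores are covered by a bounded number of unit balls, which gives the first claim.

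Off the core, $\Phi$ is regular and reduces the bundle to $T$. Write $A=A^0+A^\perp$ and $B=d_A\Phi$ accordingly, so that $B^\perp=[A^\perp,\phi]$. Then $|A^\perp|\leq C|B^\perp|$ and $|\nabla_{A^0}A^\perp|\leq C(|\nabla_{A^0}B^\perp|+|B^\perp|)$. The transverse part of the Bochner formula $\nabla_M^*\nabla_MB=B\#B$ becomes
\[
\nabla_{A^0}^*\nabla_{A^0}B^\perp-\operatorname{ad}_\phi^2B^\perp=O(\epsilon_0)\bigl(|B^\perp|+|\nabla_{A^0}B^\perp|\bigr).
\]
For small $\epsilon_0$ this gives $\Delta|B^\perp|^2\geq C^{-1}|B^\perp|^2$. By the maximum principle, $B^\perp$ and $A^\perp$ decay exponentially in $\rho$. By interpolation, so do their derivatives.

Let $U$ be the complement of balls of a large fixed radius about the $c_{j,a}$, and let $\kappa_a$ be the Chern class of the $T$-bundle around $c_{j,a}$. These classes are bounded, so we may assume that they are constant. On $U$ put $\beta=F_{A^0}-F_{A^{\bc_j}}$ and $\psi=\phi-\phi^{\bc_j}$. The form $\beta$ is closed and has no periods. We may thus extend $\beta$ and $\psi$ to $\RR^3$ with uniform bounds, keeping $\beta$ closed. By the Bogomolny equation, $f=\star\beta-d\psi$ is quadratic in $A^\perp$ on $U$, so it decays exponentially. Convolution with the fundamental solution of the flat Dirac operator gives a solution of
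\[
\star da-d\psi'=f,\qquad d^*a=0,\qquad|\nabla^l(a,\psi')|\leq C_l\,\rho^{-2-l}.
\]
Then $\star(\beta-da)=d(\psi-\psi')$, so $\psi-\psi'$ is harmonic. It lies in $L^6$ and hence vanishes, so $\beta=da$. As $U$ is simply connected, there is an isomorphism of $T$-bundles over $U$ under which $A^0=A^{\bc_j}+a$. This gives \eqref{eq-normal} on $U$.

In radial gauges on slightly larger balls, these isomorphisms are bounded in $C^\infty$ on the overlaps, so a subsequence converges. As $\pi_2(G)=0$, they extend over the balls with uniform bounds. We obtain gauge transformations $\sigma_j$ which put $M_j$ in normal form, and $\nabla_{M_\kappa}\sigma_j\in L^2$. Near infinity, the distance from $\sigma_j$ to $T$ is then in $L^2$, and the $T$-invariant part of the matrix $\sigma_j$ has derivative in $L^2$. Hence $\sigma_j-t_j\in L^6$ near infinity for some $t_j\in T$. Composing with $t_j^{-1}$, extended over the balls with uniform bounds, makes $\sigma_j$ a weak gauge transformation and preserves \eqref{eq-normal}.

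A subsequence now converges by the Arzel\`a--Ascoli theorem. Each limit has a non-empty core, and hence positive energy. So $\kappa_a>0$ by Lemma~\ref{lem-positive}.
\end{proof}

Applied to a constant sequence, this shows that every smooth monopole in $M_\kappa+H^1$ represents a point of $\M_\kappa$. The same two estimates, the maximum principle for the transverse part and convolution for the Abelian part, show that an $L^2$ solution of $\Lin_Mv=0$ satisfies \eqref{eq-normal} when $M$ is in normal form. So the tangent space is the whole $L^2$ kernel of $\Lin_M$.

\begin{definition}
Let $\bc_j$ be separating, with labels $\kappa_a>0$, and put $\M_\infty=\prod_a\M_{\kappa_a}$. We say that $p_j\in\M_\kappa$ \emph{converges along $\bc_j$} to $p\in\M_\infty$, and write $p_j\to p$, if every subsequence has a further subsequence with normal forms converging, as in Proposition~\ref{pro-compact}, to representatives of the components of $p$.
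\end{definition}

\begin{lemma}\label{lem-weak}
Such limits are unique. Suppose that $p_j$ has representatives $M^{\bc_j}+m_j$, with $m_j$ bounded in $L^2$ and $m_j(\cdot+c_{j,a})\to m_a$ weakly on compact sets. Then the pairs $M_{\kappa_a}+m_a$ represent a point $p\in\M_\infty$, and $p_j\to p$.
\end{lemma}
\begin{proof}
Any subsequence has a further subsequence with normal forms along some $\bc_j'$. Both $\phi_j-\phi^{\bc_j}$ and $\phi_j-\phi^{\bc_j'}$ are bounded in $L^2$, and hence so is $\phi^{\bc_j}-\phi^{\bc_j'}$. Since $1/|x|$ is not square-integrable at infinity, each $c_{j,a}$ is at bounded distance from a point of $\bc_j'$ with the same label, and conversely. We may therefore take $\bc_j'=\bc_j$.

The weak gauge transformations $\sigma_j$ from the normal forms to the given representatives have derivatives bounded in $L^2$. By the Kato and Sobolev inequalities, $\sigma_j-1$ is bounded in $L^6$. Near each centre a subsequence converges weakly in $H^1_{\rm loc}$ to a weak gauge transformation, which takes the limit of the normal forms to $M_{\kappa_a}+m_a$. The same argument applied to two sequences of normal forms gives uniqueness.
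\end{proof}

\subsection{Distances}

Write $\|\cdot\|_*$ for the norm of $L^{6/5}\cap L^2$. Let $M$ be a pair with bounded curvature and with $\|\Bog(M)\|_*$ small. By \eqref{eq-weitz} and the Kato and Sobolev inequalities,
\[
\|u\|_{L^6}\leq C\|\Lin_M^*u\|,\qquad\|m\|_{H^1}\leq C(\|\Lin_Mm\|+\|m\|),
\]
the first for compactly supported $u$. The Riesz representation theorem then gives a right inverse $Q_M$ of $\Lin_M$, with image orthogonal to the $L^2$ kernel. We have
\begin{equation}\label{eq-inverse}
\|Q_Mf\|_{H^1}\leq C\|f\|_*,\qquad\|m\#m'\|_*\leq C\|m\|_{H^1}\|m'\|_{H^1},
\end{equation}
with constants depending only on the curvature bound. We will use the following consequences.

Firstly, if $b$ is small in $H^1$, the contraction principle solves
\[
f=-\Bog(M+b)-2b\#Q_Mf-Q_Mf\#Q_Mf,\qquad\|f\|_*\leq2\|\Bog(M+b)\|_*.
\]
Then $M+b+Q_Mf$ is a monopole, which we call the \emph{correction} of $M+b$. It is smooth when $M$ and $b$ are.

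Secondly, let $M(t)$ be the horizontal lift of a geodesic with initial velocity $v$. Differentiating $\Lin_M\dot M=0$ gives $\Lin_M\ddot M=\dot M\#\dot M$, and the geodesic equation is $\Pi\ddot M=0$. So $\ddot M=Q_M(\dot M\#\dot M)$, and for small $t|v|$ we have, uniformly on $\M_\kappa$,
\begin{equation}\label{eq-geodesic}
\|M(t)-M(0)-tv\|\leq Ct^2|v|^2,\qquad\|M(t)-M(0)\|_{H^1}\leq Ct|v|.
\end{equation}

Thirdly, let $M$ be a monopole, $v\in\ker\Lin_M$, and $\sigma$ a weak gauge transformation. We have $\sigma M-M=-(\nabla_M\sigma)\sigma^{-1}$, and $\nabla_M\sigma$ is orthogonal to $v$. Therefore
\begin{equation}\label{eq-quadratic}
|\langle\sigma M-M,v\rangle|\leq C\|\nabla_M\sigma\|\,\|\sigma-1\|_{L^6}\|v\|_{L^3}\leq C\|\sigma M-M\|^2\|v\|.
\end{equation}

Let $d$ be the Riemannian distance, taken to be infinite between different components. Let $\delta\leq d$ be the infimum of the $L^2$ distances between representatives. On $\M_\infty$ we add the squares of the distances on the factors.

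\begin{corollary}\label{cor-distance}
\leavevmode
\begin{enumerate}
\item If $p_j\to p$ along $\bc_j$ and $\delta(p_j,p_j')$ is bounded, then a subsequence of $p_j'$ converges along $\bc_j$ to some $p'$ with $\delta(p,p')\leq\liminf\delta(p_j,p_j')$.
\item The Hausdorff distance between the cores of $p$ and $p'$ is bounded in terms of $\delta(p,p')$.
\item The function $\delta$ is a proper metric inducing the topology of $\M_\kappa$, and its length metric is $d$. In particular, $\M_\kappa$ is complete.
\end{enumerate}
\end{corollary}
\begin{proof}
For (1), represent $p_j$ by its normal form, choose a nearly closest representative of $p_j'$, and apply Lemma~\ref{lem-weak}. Part (2) follows from (1) and Proposition~\ref{pro-compact}, by contradiction.

For (3), take $p_j$ constant and $\bc_j=\{0\}$. Convergence of normal forms is then convergence in $\mathscr C_\kappa$, by \eqref{eq-normal}. So $\delta$-bounded sets are relatively compact, the infimum defining $\delta$ is attained, and $\delta$ is a metric inducing the usual topology. Now let $v$ be a unit tangent vector at $p$. If $\|\sigma M(0)-M(t)\|\leq t$, then pairing with $v$ and using \eqref{eq-geodesic} and \eqref{eq-quadratic} gives $\|\sigma M(0)-M(t)\|\geq t-Ct^2$. Hence $\delta(p,p')/d(p,p')\to1$ as $p'\to p$, and the two metrics give the same lengths.
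\end{proof}

\subsection{Convergence of the moduli spaces}

\begin{theorem}\label{thm-cluster}
Let $\bc_j$ be separating, with labels $\kappa_a>0$. There are open embeddings $\Psi_j$ into $\M_\kappa$, defined on open sets which exhaust $\M_\infty$, with the following properties.
\begin{enumerate}
\item We have $p_j\to p$ along $\bc_j$ if and only if $\Psi_j^{-1}(p_j)\to p$.
\item The pullbacks of $g,I_1,I_2,I_3$ converge smoothly on compact sets to the product structure.
\item Suppose that $p_j\to p$ with convergent normal forms. In these gauges, let $e_j$ be bounded in $L^2$, with $e_j(\cdot+c_{j,a})\to e_a$ weakly on compact sets. Then $d\Psi_j^{-1}(\Pi e_j)\to(\Pi e_a)_a$.
\end{enumerate}
\end{theorem}
\begin{proof}
We first show that every $p\in\M_\infty$ is a limit. Let $M_{\kappa_a}+m_a$ be tame representatives, cut off each $m_a$ between the radii $L$ and $2L$, and add the translates to $M^{\bc_j}$. As $j\to\infty$, the error in the Bogomolny equation near each centre converges to a term of size $O(L^{-3})$ supported in the shell. Its norm $\|\cdot\|_*$ is $O(L^{-1/2})$. Let $L\to\infty$ slowly with $j$. The corrections then exist, are $o(1)$ away in $H^1$, and converge to $p$ by Lemma~\ref{lem-weak}.

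Next, let $p_j\to p$ and $p_j'\to p'$. We claim that
\begin{equation}\label{eq-GH}
d(p_j,p_j')\to d(p,p').
\end{equation}
Suppose that, along a subsequence, $p_j$ and $p_j'$ are joined by $\ell$-Lipschitz paths on $[0,1]$. By Corollary~\ref{cor-distance}, a further subsequence converges at rational times, and the limit extends to a path which is $\ell$-Lipschitz for $\delta$, and hence for $d$. Thus $d(p,p')\leq\liminf d(p_j,p_j')$.

For the opposite inequality, suppose that $M$ and $M+b$ are smooth monopoles, with $b$ small in $H^1$. Then $\Bog(M+tb)=(t^2-t)\,b\#b$. The corrections of $M+tb$ therefore have $f_0=f_1=0$ and $\|\dot f_t\|_*\leq C\|b\|_{H^1}^2$. By Corollary~\ref{cor-distance}(3),
\begin{equation}\label{eq-upper}
d([M],[M+b])\leq\|b\|+C\|b\|_{H^1}^2.
\end{equation}
Now let $d(p,p')=\epsilon$ be small, and pass to convergent normal forms. By \eqref{eq-geodesic}, an element of $\prod\mathscr G_{\kappa_a}$ brings the limiting representative of $p'$ within $\epsilon$ of that of $p$ in $L^2$, and within $C\epsilon$ in $H^1$. Approximate this element by smooth compactly supported gauge transformations, and apply their translates to the normal forms of $p_j'$. By \eqref{eq-normal}, the $L^2$ and $H^1$ distances between the normal forms converge to those between their limits. So \eqref{eq-upper} gives $\limsup d(p_j,p_j')\leq\epsilon+C\epsilon^2$. Subdividing a minimising geodesic, each point of which is a limit, proves \eqref{eq-GH}.

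Together with Corollary~\ref{cor-distance}(1), this shows that $(\M_\kappa,p_j)$ converges to $(\M_\infty,p)$ in the pointed Gromov--Hausdorff sense. Both spaces have dimension $4|\kappa|$. Complete Ricci-flat manifolds which converge in this sense to a smooth manifold of the same dimension converge smoothly \cite[Theorem 7.3]{CC97}. Applying this to each component of $\M_\infty$ gives maps $\Psi_j$ which satisfy (1) and under which the metrics converge.

It remains to identify tangent vectors. Suppose that $d\Psi_j^{-1}v_j\to v$, and that the normal forms converge to $N=(N_a)$. Along a subsequence, $v_j$ converges weakly near the centres to some $v'\in\bigoplus\ker\Lin_{N_a}$. For small fixed $t$ we have $\exp(tv_j)\to\exp(tv)$. By \eqref{eq-geodesic} and Lemma~\ref{lem-weak}, the point $\exp(tv)$ has a representative $N+tv'+O(t^2)$. It also has the horizontal representative $N(t)=N+tv+O(t^2)$. Applying \eqref{eq-quadratic} at $N(t)$ and letting $t\to0$ gives $v'=v$.

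Since $\|v_j\|\to\|v\|$, no norm is lost. So $v_j$ converges strongly near the centres and has uniformly small norm far from them. Hence $\langle e_j,v_j\rangle\to\sum\langle e_a,v_a\rangle$, which proves (3). Taking $e_j=I_lv_j$ shows that the complex structures converge locally uniformly. As they are parallel, they converge smoothly.
\end{proof}

In particular, $\M_\kappa\neq\emptyset$ for all $\kappa>0$. From now on we use $\Psi_j$ to compare vector fields and spinors, and a superscript $(a)$ refers to the $a$-th factor of $\M_\infty$. Let $Z(p)$ be the greatest distance from the $x_3$-axis of a point in the core of $p$.

\begin{lemma}\label{lem-fields}
The following limits hold uniformly on compact sets, and smoothly in the case of Killing fields.
\begin{enumerate}
\item We have $\xi_H\to\sum\xi_H^{(a)}$. If the $V_j$ are uniformly bounded and $V_j(\cdot+c_{j,a})\to V_a$ locally uniformly, then $W_{V_j}\to\sum W_{V_a}^{(a)}$.
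\item If the centres lie on the $x_3$-axis, in increasing order, then
\[
R\to\sum_aR^{(a)}+\frac12\sum_{a<b}\bigl(\xi^{(a)}_{\kappa_b}-\xi^{(b)}_{\kappa_a}\bigr).
\]
\item If $Z_j=\max_a|\partial_\theta(c_{j,a})|\to\infty$ and $\partial_\theta(c_{j,a})/Z_j\to z_a$, then $R/Z_j$ converges to the non-zero parallel field $\sum W^{(a)}_{z_a}$.
\end{enumerate}
Consequently, $\xi_H$ and $\nabla\xi_H$ are bounded, $1+|R|$ is comparable to $1+Z$, and $R$ grows at most linearly with distance. Moreover, $|\nabla R|$ and $g(R,\xi_H)$ are bounded where $Z$ is bounded, and are $o(Z)$ as $Z\to\infty$.
\end{lemma}
\begin{proof}
For (1), apply Theorem~\ref{thm-cluster}(3) to $d_{M_j}(\chi H)$ and $\iota_{V_j}F_{M_j}$. For (2) and (3), we may replace $u$ in \eqref{eq-R} by
\[
u_j=-\frac\chi2\sum_a\frac{(x-c_{j,a})_3}{|x-c_{j,a}|}\,\kappa_a,
\]
which has the same limit at infinity. The field $\partial_\theta$ is the sum of the rotation about the vertical line through $c_{j,a}$ and the constant $\partial_\theta(c_{j,a})$. On the Abelian field of $c_{j,a}$, the contribution of this rotation cancels that of the $a$-th term of $u_j$. With \eqref{eq-normal}, this gives
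\[
|\iota_{\partial_\theta}F_{M_j}+d_{M_j}u_j|\leq C(1+Z_j)\rho^{-2}.
\]
So Theorem~\ref{thm-cluster}(3) applies, after dividing by $Z_j$ in case (3). In case (2), the quotient in the $b$-th term of $u_j$ tends, near $c_{j,a}$, to $-1$ for $b>a$ and to $+1$ for $b<a$. This gives the stated limit.

Killing fields which converge uniformly converge smoothly, by elliptic regularity. The final assertions follow by contradiction from Proposition~\ref{pro-compact}, since the centres can be placed on the axis when $Z$ is bounded. For the linear growth we also use Corollary~\ref{cor-distance}(2).
\end{proof}

\section{Walls and vanishing theorems}\label{sec-kernel}

We can now study the operators $D_\gamma$. We first find when they are Fredholm, following the geometric method for many-body Schr\"odinger operators \cite[Chapter 3]{CFKS87}, and then constrain their kernels.

\subsection{Fredholmness}

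Let $P=D+i\cl(U)$, with $U$ bounded and $T$-invariant. Since $\xi_H$ and $\nabla\xi_H$ are bounded, a spinor of weight $n$ satisfies
\begin{equation}\label{eq-support}
|n|\,\|u\|\leq C\|u\|_{H^1}\leq C\bigl(\|Pu\|+(1+\sup|U|)\|u\|\bigr).
\end{equation}
So $\|Pu\|\geq\|u\|$ outside a finite set of weights, which depends only on a bound for $U$.

\begin{lemma}\label{lem-local}
Let $P_j=D+i\cl(U_j)$, with $U_j$ continuous, $T$-invariant and uniformly bounded. Let $\varrho_j$ be non-negative functions on $\M_\kappa$, and let $\lambda>0$. Suppose that, whenever $\varrho_{j_i}(p_i)\to\infty$, a subsequence of $p_i$ converges along some configurations, with $U_{j_i}$ converging locally uniformly, and the limiting operator satisfies $\|P_\infty u\|\geq2\lambda\|u\|$ in weight $n$. Then there is an $L$ such that $\|P_ju\|\geq\lambda\|u\|$ for all $j$ and all $u$ of weight $n$ vanishing where $\varrho_j<L$.
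\end{lemma}
\begin{proof}
Fix $\ell$. If $L$ is large and the support of $u$ also has diameter at most $\ell$, then $\|P_ju\|\geq\frac32\lambda\|u\|$. Otherwise, Theorem~\ref{thm-cluster} and Rellich's lemma would produce a non-zero spinor of weight $n$ on $\M_\infty$ violating the hypothesis.

The $T$-orbits have bounded diameter and $\M_\kappa$ is Ricci-flat. By the Bishop--Gromov inequality, for large $\ell$ there are $T$-invariant Lipschitz functions $\zeta_k$, with supports of diameter at most $\ell$, such that $\sum\zeta_k^2=1$ and $\sum|d\zeta_k|^2\leq C\ell^{-2}$. The result now follows from
\[
\|P_ju\|^2=\sum_k\|P_j(\zeta_ku)\|^2-\sum_k\bigl\||d\zeta_k|u\bigr\|^2.\qedhere
\]
\end{proof}

\begin{theorem}\label{thm-walls}
The operator $D_\gamma$ fails to be Fredholm if and only if $\gamma$ is a sum of two or more occupied charges of equal slope. Hence $D_{Y-s\mu}$ fails to be invertible in weight $n$ on $\M_\kappa$ if and only if $(\kappa,n)$ is a sum of one or more occupied charges of slope $s$.
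\end{theorem}
\begin{proof}
The second statement follows from the first and \eqref{eq-split}. We use induction on $|\kappa|$, and we may assume that $\nu_Y(\gamma)=0$.

On a product $\M_\infty$ with $r\geq2$ factors, the limit of $D_Y$ is the graded sum of the operators $D_Y$ of the factors, so its square is the sum of their squares. We decompose it under $T^r$. By \eqref{eq-support} and the inductive hypothesis, it is invertible in weight $n$ unless $n=\sum n_a$, with each $(\kappa_a,n_a)$ a sum of occupied charges of slope $0$.

Suppose that $\gamma$ has no decomposition as in the statement. There are finitely many such products, so Lemma~\ref{lem-local} applies, with $\varrho$ the diameter of the core. The set $\N_\kappa\cap\{\varrho<L\}$ is relatively compact, by Proposition~\ref{pro-compact}. Testing on spinors which vary slowly along $\RR^3$, we find that $D_\gamma$ is bounded below outside a compact set. So it is Fredholm.

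Conversely, a decomposition gives, for each $\epsilon>0$, a non-zero compactly supported spinor $u$ of weight $n$ on such a product with $\|D_Yu\|\leq\epsilon\|u\|$. Transfer it by $\Psi_j$ and project to weight $n$. By \eqref{eq-split}, the resulting spinors satisfy $\|D_\gamma u_j\|\leq2\epsilon\|u_j\|$ for large $j$, and their supports leave $\RR^3\times K$ for every compact $K\subset\N_\kappa$. So $D_\gamma$ is not Fredholm.
\end{proof}

By \eqref{eq-support}, only finitely many decompositions of $\gamma$ are relevant for $Y$ in a bounded set. This gives the genericity statement in the introduction. The criterion proposed in \cite{MRV15} also asks for a non-zero pairing between the constituents. That condition cannot be kept in general, since $D_{2\gamma_{i,l}}$ is never Fredholm.

\subsection{The absence of exotics}

Use the complex structure $I_3$ on the leaves of $\N_\kappa$, and let $\bar\omega$ be the conjugate of their holomorphic symplectic form, viewed as a parallel form on $\N_\kappa$. The operator $\bar\omega\wedge$ and its adjoint generate an action of $\mathfrak{sl}_2$ on $S^0$. Its invariants are the \emph{primitive} forms of type $(0,|\kappa|-1)$.

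\begin{theorem}\label{thm-exotics}
For all $\gamma$ and $Y$, the elements of $\Hs_\gamma(Y)$ are primitive of type $(0,|\kappa|-1)$. In particular, they are even.
\end{theorem}
\begin{proof}
The form $d\xi_Y^\flat$ has type $(1,1)$ for every complex structure. So $D_\gamma=\sqrt2(\bar\partial_Y+\bar\partial_Y^*)$ with $\bar\partial_Y^2=0$, and the Lichnerowicz formula shows that $D_\gamma^2$ commutes with $\mathfrak{sl}_2$. By completeness, $\Hs_\gamma(Y)$ is preserved by $\mathfrak{sl}_2$ and annihilated by $\bar\partial_Y$ and $\bar\partial_Y^*$.

Since $\mathcal L_R\bar\omega=\pm i\bar\omega$, we have $\bar\omega=d\beta$ for the $T$-invariant $(0,1)$-form $\beta=\mp i\,\iota_R\bar\omega$. It grows at most linearly, by Lemma~\ref{lem-fields}. We now follow \cite{Hit00}. On a component of $\N_\kappa$, let $\zeta$ be a $T$-invariant cutoff which falls from $1$ to $0$ between the distances $L$ and $2L$ from a fixed orbit, with $|d\zeta|\leq C/L$. For $u\in\Hs_\gamma(Y)$,
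\[
0=\langle\bar\partial_Y(\zeta\beta\wedge u),\bar\omega\wedge u\rangle
=\int\zeta\,|\bar\omega\wedge u|^2+\langle\bar\partial\zeta\wedge\beta\wedge u,\bar\omega\wedge u\rangle.
\]
The last term is bounded by a constant times the integral of $|u|^2$ over the support of $d\zeta$, which tends to $0$ as $L\to\infty$. So $\bar\omega\wedge$ vanishes on $\Hs_\gamma(Y)$, and hence so does all of $\mathfrak{sl}_2$.
\end{proof}

\subsection{Two vanishing results}

Given $\kappa$, write $Y_\kappa=Y-\frac{(\kappa,Y)}{(\kappa,\mu)}\mu$. Then $\xi_{Y_\kappa}$ is the component of $\xi_Y$ along the leaves.

\begin{proposition}\label{pro-vanish}
If $|\kappa|\geq2$ and $n(Y_\kappa)\geq0$, then $\Hs_\gamma(Y)=0$. In particular, for $Y=0$ only the simple dyons are occupied.
\end{proposition}
\begin{proof}
Put $\xi=\xi_{Y_\kappa}$ and $\nabla^\pm=\nabla\pm i\xi^\flat$ along the leaves. Then
\begin{align*}
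D_\gamma^2&=(\nabla^+)^*\nabla^++i\cl(d\xi^\flat)\\
&=(\nabla^-)^*\nabla^--4i\nabla_\xi+i\cl(d\xi^\flat)=(\nabla^-)^*\nabla^-+4n(Y_\kappa).
\end{align*}
So an element of the kernel has locally constant norm. The volume form of $\N_\kappa$ is a multiple of $\tau_0^\flat\wedge(\omega\wedge\bar\omega)^{|\kappa|-1}$, which is exact. Each component is therefore non-compact. Being complete and Ricci-flat, it has infinite volume.
\end{proof}

\begin{proposition}\label{pro-large}
Let $H\in\tor$ be regular, with $(\kappa,H)=0$, and suppose that $(\kappa',H)\neq0$ whenever $\kappa'>0$ and $\kappa-\kappa'>0$. Then, for each $n$, the operator $D_\gamma(tH)$ is invertible for large $t$.
\end{proposition}
\begin{proof}
In weight $n$ we have $D_\gamma(tH)^2=\nabla^*\nabla+t^2|\xi_H|^2+O(t)$. So it suffices to bound $|\xi_H|$ from below. If there is no such bound, Proposition~\ref{pro-compact} and Lemma~\ref{lem-fields} give a point of some $\M_\infty$ at which every $\xi_H^{(a)}$ vanishes. Pairing with $\tau_0^{(a)}$ gives $(\kappa_a,H)=0$, so $r=1$. Now $\xi_H=d_M(\chi H+u)$ for some $u$ in the Lie algebra of $\mathscr G_\kappa$. The monopole thus has a parallel section conjugate to $H$. It is therefore Abelian on $\RR^3$, and hence trivial, contradicting $\kappa\neq0$.
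\end{proof}

\section{Wall-crossing}\label{sec-wc}

We now introduce the confined operators and prove that their indices obey the wall-crossing formula. We then relate these indices to the spaces $\Hs_\gamma(Y)$ and find the initial data.

We fix an arbitrary bound on $|\kappa|$ and set $X_\gamma=0$ beyond it. Rational functions of $y$ are expanded in $\ZZ((y^{-1}))$. A number $s$ is \emph{free} for $Y$ if it is not the slope of an occupied charge within the bound. By Theorem~\ref{thm-walls} and \eqref{eq-support}, this means that $D_{Y-s\mu}$ is invertible on each $\M_\kappa$ under consideration. So freeness is an open condition on $(Y,s)$, and for fixed $Y$ it fails only for a locally finite set of $s$.

\subsection{The confined operators}

Let $s\leq s'$ be free. Choose a smooth non-decreasing function $h$, equal to $s$ near $-\infty$ and to $s'$ near $+\infty$. For $\Lambda,\eta>0$, put
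\[
V=h(x_3)\,\partial_0+\eta\,\frac{\partial_\theta}{\sqrt{\Lambda^2+|\partial_\theta|^2}},\qquad P=D_Y-i\cl(W_V).
\]
We take $\eta$ so small that every $\eta(\kappa,\mu)^{1/2}$ is less than half of the spectral gaps of all the operators $D_{Y-s\mu}$ and $D_{Y-s'\mu}$. The operator $P$ is odd, and it commutes with $T$ and with $\mathcal L_R$.

\begin{lemma}\label{lem-confine}
For each weight $(n,w)$ there are $\lambda,L>0$ such that $\|Pu\|\geq\lambda\|u\|$ whenever $u$ has that weight and vanishes on one of the sets
\[
B_1=\{p:|x_3|<L\text{ on the core of }p\},\qquad B_2=\{p:Z(p)<L\}.
\]
Moreover, $P$ is Fredholm in each weight $(n,w)$, and it is bounded below, uniformly in $(n,w)$, for $w$ sufficiently negative.
\end{lemma}
\begin{proof}
For $B_1$ we apply Lemma~\ref{lem-local}, with $\varrho$ the maximum of $|x_3|$ on the core. By Lemma~\ref{lem-fields}, each limiting operator is a graded sum. One of the clusters has $x_3\to\pm\infty$. By \eqref{eq-W-bound}, the corresponding summand differs from $D_{Y-s\mu}$ or $D_{Y-s'\mu}$ by less than half of its gap. This gives the required lower bound.

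For $B_2$, put $N=-R/\sqrt{1+|R|^2}$. We have $\{D,i\cl(N)\}=-2i\nabla_N+O(|\nabla N|)$ and $\nabla_R=iw+O(|\nabla R|)$. Hence
\[
\operatorname{Re}\langle Pu,i\cl(N)u\rangle\geq\int\frac{g(R,W_V-\xi_Y)-C|\nabla R|-w}{\sqrt{1+|R|^2}}\,|u|^2.
\]
In the situation of Lemma~\ref{lem-fields}(3), the function $g(R,W_V)/Z_j$ converges to $\eta\sum_a|z_a|(\kappa_a,\mu)>0$. The other estimates in that lemma then give
\begin{equation}\label{eq-virial}
\|Pu\|\,\|u\|\geq\int\frac{C^{-1}|R|-C-w}{\sqrt{1+|R|^2}}\,|u|^2,
\end{equation}
with $C$ independent of $(n,w)$. This proves the claims about $B_2$ and about negative $w$.

Lastly, put $\zeta_i=\min(1,d(\cdot,B_i)/\ell)$. These functions are invariant, so
\begin{equation}\label{eq-tight}
\lambda\|\zeta_iu\|\leq\|\zeta_iPu\|+\ell^{-1}\|u\|\qquad(i=1,2)
\end{equation}
for every $u$ of weight $(n,w)$. Where both $\zeta_i$ are less than $1$, the cores lie in a fixed ball, by Corollary~\ref{cor-distance}(2). This set is relatively compact. Taking $\ell$ large and using Rellich's lemma shows that $P$ is Fredholm.
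\end{proof}

Let $\operatorname{ind}_{\gamma,w}P$ be the index of $P$ on $\M_\kappa$ in weight $(n,w)$, from even to odd spinors. We define
\[
\sA_{s,s'}(Y)=1+\sum_\gamma\sum_w(\operatorname{ind}_{\gamma,w}P)\,y^{-2w}X_\gamma.
\]
Only finitely many $\gamma$ occur, by \eqref{eq-support}, and the coefficients lie in $\ZZ((y^{-1}))$. By \eqref{eq-W-bound}, the operator $P$ depends continuously in norm on all the choices. So $\sA_{s,s'}(Y)$ is independent of $h$, $\eta$ and $\Lambda$, and it is locally constant in $(Y,s,s')$ as long as $s$ and $s'$ are free. Also $\sA_{s,s}=1$, since $P$ is invertible in that case.

\subsection{Factorisation}

\begin{proposition}\label{pro-factor}
If $s\leq s'\leq s''$ are free, then $\sA_{s,s''}=\sA_{s,s'}\,\sA_{s',s''}$.
\end{proposition}
\begin{proof}
Let $h_1$ and $h_2$ be functions for the two intervals, with operators $P^{(1)}$ and $P^{(2)}$ defined using the same small $\eta$ and the same $\Lambda$. We compute $\sA_{s,s''}$ with the operators $P_j$ defined by the functions
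\[
h_1(x_3+j)+h_2(x_3-j)-s'.
\]
Fix $\kappa$ and $(n,w)$. Take the centres $(0,0,-j)$ and $(0,0,j)$, with labels $\kappa_1$ and $\kappa_2$, and let
\[
\M_\infty=\bigsqcup_{\kappa_1+\kappa_2=\kappa}\M_{\kappa_1}\times\M_{\kappa_2}.
\]
A label may be zero, in which case its centre and factor are omitted. By Lemma~\ref{lem-fields}(1), $P_j$ converges to the graded sum $P_\infty$ of $P^{(1)}$ and $P^{(2)}$. By Lemma~\ref{lem-fields}(2), the limiting action gives a product of spinors of weights $(n_1,w_1)$ and $(n_2,w_2)$ the weight
\[
n=n_1+n_2,\qquad w=w_1+w_2-\tfrac12\langle\gamma_1,\gamma_2\rangle,
\]
where $\gamma_a=(\kappa_a,n_a)$. By \eqref{eq-support} and Lemma~\ref{lem-confine}, all but finitely many of the summands of total weight $(n,w)$ are uniformly bounded below. The others are graded sums of Fredholm operators, whose indices multiply. So $P_\infty$ is Fredholm in weight $(n,w)$, and its index is the coefficient of $y^{-2w}X_\gamma$ in $\sA_{s,s'}\sA_{s',s''}$. We must show that $P_j$ has the same index for large $j$.

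The proof of Lemma~\ref{lem-confine} applies uniformly in $j$ if, in the definition of $B_1$, we replace $|x_3|$ by the distance from $x_3$ to $\{\pm j\}$. Indeed, a cluster for which this distance tends to infinity sees one of the three free constants $s,s',s''$. So \eqref{eq-tight} holds uniformly. By Proposition~\ref{pro-compact} and Theorem~\ref{thm-cluster}, for fixed $\ell$ and large $j$ the set where both $\zeta_i<1$ lies in the image of a fixed compact subset of $\M_\infty$.

Choose smooth compactly supported spinors of weight $(n,w)$ on $\M_\infty$, say $\varphi_1,\dots,\varphi_p$ and $\psi_1,\dots,\psi_q$, close to bases of the even and odd kernels of $P_\infty$. Then the operator
\[
(u,z)\mapsto\Bigl(P_\infty u+\sum z_k\psi_k,\ \bigl(\langle u,\varphi_k\rangle\bigr)_k\Bigr),
\]
defined for even $u\in H^1$ of weight $(n,w)$ and $z\in\CC^q$, is invertible. Transfer the $\varphi_k$ and $\psi_k$ to $\M_\kappa$ and project them to weight $(n,w)$. They converge to the original spinors, because the group actions converge. Form the analogous operators from $P_j$, and enlarge $L$ so that the transferred spinors are supported in $B_1\cap B_2$.

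Suppose that infinitely many of these operators have a unit vector $(u_j,z_j)$ in their kernel. Then $u_j$ is bounded in $H^1$, and \eqref{eq-tight} gives $\|\zeta_iu_j\|\leq(\lambda\ell)^{-1}$ for every $\ell$. By Rellich's lemma, a subsequence converges to a unit vector in the kernel of the limit, which is impossible. The same argument applies to the adjoints. So these operators are invertible for large $j$, and $P_j$ has index $p-q$.
\end{proof}

For any $s\in\RR$, put $\sA_s(Y)=\sA_{s-\epsilon,s+\epsilon}(Y)$ for small $\epsilon>0$. The operator defining it can be taken arbitrarily close to $D_{Y-s\mu}$. By Theorem~\ref{thm-walls}, the coefficient of $X_\gamma$ therefore vanishes unless $\gamma$ is a sum of occupied charges of slope $s$. We write
\[
\sA_s(Y)=1+\sum_{\nu_Y(\gamma)=s}\sa_Y(\gamma)X_\gamma.
\]
The coefficients $\sa_Y(\gamma)$ do not depend on our bound for $|\kappa|$. Proposition~\ref{pro-factor} and local constancy now give the formula of Kontsevich and Soibelman for these series.

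\begin{corollary}\label{cor-KS}
Fix $Y$ and $s$. For small $\epsilon$, and $Y'$ sufficiently close to $Y$,
\[
\sA_s(Y)=\prod_{|s'-s|<\epsilon}\sA_{s'}(Y'),
\]
with $s'$ increasing from left to right. Only charges with $\nu_Y(\gamma)=s$ occur in the factors.
\end{corollary}

The last statement holds because, by \eqref{eq-support}, only finitely many charges occur while $Y'$ and $s'$ are bounded.

\subsection{The Fredholm coefficients}

\begin{proposition}\label{pro-coefficient}
There is a sign $\varepsilon=\pm1$, independent of all the data, such that if $D_\gamma(Y)$ is Fredholm then
\[
\sa_Y(\gamma)=\frac{\varepsilon}{y^{-1}-y}\operatorname{ch}\Hs_\gamma(Y).
\]
\end{proposition}
\begin{proof}
We may assume that $\nu_Y(\gamma)=0$. Use the interval $(-\epsilon,\epsilon)$, with $\eta\leq\epsilon$, and a function $h(x_3)=h_0(x_3/\Lambda)$. Let $P_0$ be the operator obtained from $P$ by replacing $W_V$ with $\sum_lV^l(\bar x)\tau_l$. It is the graded sum of $D_\gamma$, an operator on the $\bar x_3$-line, and an operator on the $(\bar x_1,\bar x_2)$-plane.

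Put $m=(\kappa,\mu)$. Up to a constant factor, the two halves of the operator on the line are $\pm\partial+mh$. Its kernel is spanned by $\exp(-m\int h)$. The operator on the plane is a Dirac operator in a magnetic field. As in \cite{AC79}, for a suitable choice of the coordinate $z=\bar x_1\pm i\bar x_2$, its kernel is spanned by
\[
z^l\exp\bigl(-m\eta\sqrt{\Lambda^2+|z|^2}\bigr)\sqrt{dz},\qquad l\geq0.
\]
These all have the same parity. Their weights are $l+\frac12$ rather than $-l-\frac12$, since \eqref{eq-virial} also holds for this operator. In a fixed weight, the essential spectra of the two operators are at distance $\epsilon\sqrt m$ and $\eta\sqrt m$ from $0$, whatever the value of $\Lambda$.

Hence $P_0$ is Fredholm in each weight, with essential spectrum bounded away from $0$ uniformly in $\Lambda$. By Theorem~\ref{thm-exotics}, its index series is
\[
\pm(y^{-1}+y^{-3}+\cdots)\operatorname{ch}\Hs_\gamma(Y).
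\]
This has the stated form. The sign depends only on the orientation of the frame $\tau_0,\dots,\tau_3$, which is universal.

Now consider the bundle endomorphism $\Theta=P-P_0$. By \eqref{eq-W-bound}, $|\Theta|\leq C\epsilon$ everywhere. Since $V$ varies slowly, $\Theta\to0$ uniformly on $\RR^3\times K$ as $\Lambda\to\infty$, for every compact $K\subset\N_\kappa$. Let $\pi$ be the projection onto $L^2(\RR^3,\CC^4)\otimes\Hs_\gamma(Y)$. As $\Hs_\gamma(Y)$ is finite-dimensional, $\Theta\pi\to0$ in norm. As $D_\gamma$ is bounded below off its kernel, $\|\Theta(1-\pi)u\|\leq\frac12\|P_0u\|$ for small $\epsilon$. We fix such an $\epsilon$, then $\eta$, and then take $\Lambda$ large. In each weight, the self-adjoint operators $P_0+t\Theta$, for $t\in[0,1]$, are then bounded below on a subspace of finite codimension. So they are Fredholm, and $P$ and $P_0$ have the same index.
\end{proof}

\subsection{The initial data}

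For each simple dyon, put
\[
f_{i,l}(X)=1+\sum_{k\geq1}\sa_Y(k\gamma_{i,l})X^k.
\]
By Lemma~\ref{lem-positive}, this series is computed on moduli spaces of $\SU(2)$-monopoles. There $\xi_Y$ is a multiple of $\xi_\mu$, so the series does not depend on $Y$. It depends only on $l$, $\alpha_i(\mu)$ and the length of $\alpha_i$.

\begin{lemma}\label{lem-small}
Given a bounded interval, for $Y$ sufficiently small the only occupied charges with slope in that interval are simple dyons. Moreover,
\[
\sA_s(0)=\prod_{\nu_0(\gamma_{i,l})=s}f_{i,l}(X_{\gamma_{i,l}}).
\]
\end{lemma}
\begin{proof}
Only finitely many charges are relevant. If $\gamma$ is occupied for arbitrarily small $Y$, then $D_\gamma(0)$ is not invertible. By Theorem~\ref{thm-walls} and Proposition~\ref{pro-vanish}, $\gamma$ is then a sum of simple dyons with a common value $s$ of $\nu_0$. Each of them satisfies $l\alpha_i=s(\alpha_i^\vee,\cdot)$. So $n=s(\kappa,\cdot)$, and $n(Y_\kappa)=0$ for every $Y$. Proposition~\ref{pro-vanish} now forces $|\kappa|=1$.

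For generic small $Y$, these simple dyons have distinct slopes. Each non-trivial factor in Corollary~\ref{cor-KS} is then one of the $f_{i,l}(X_{\gamma_{i,l}})$, and these factors commute.
\end{proof}

\begin{proposition}\label{pro-dilog}
We have $\varepsilon=1$ and $f_{i,l}=E$.
\end{proposition}
\begin{proof}
By choosing the mass and the inner product to match, it suffices to treat $G=\SU(3)$ and $f=f_{1,l}$. We have $\nu_0(\gamma_{i,l'})=l'\vartheta$ for a constant $\vartheta>0$. Let $Y_t$ satisfy $(\alpha_1^\vee,Y_t)=0$ and $(\alpha_2^\vee,Y_t)=t$, and write $\nu_t$ and $\sa_t$ for the slopes and coefficients at $Y_t$. We discard all charges with $k_2\geq2$.

The occupied charges with $k_2=0$ are the $\gamma_{1,l'}$, by Lemma~\ref{lem-positive} and Proposition~\ref{pro-vanish}. Their slopes are constant, whereas the slope of a charge with $k_2=1$ increases strictly with $t$. By Corollary~\ref{cor-KS}, the coefficient of such a charge can change only when its slope passes a value $l'\vartheta$. Let $\Sigma_-$ and $\Sigma_+$ be the sums of the terms $\sa_t(\gamma)X_\gamma$ over the charges which pass this value at a given time, taken just before and just after it. Then
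\begin{equation}\label{eq-conjugate}
\Sigma_+=f_{1,l'}(X_{\gamma_{1,l'}})^{-1}\,\Sigma_-\,f_{1,l'}(X_{\gamma_{1,l'}}).
\end{equation}

Put $\beta=\gamma_{2,l-1}$ and consider the charges
\[
\gamma=\bigl(k\alpha_1^\vee+\alpha_2^\vee,\ n_1\alpha_1+(l-1)\alpha_2\bigr),
\]
at times $t>0$ for which $\nu_t(\gamma)\notin\vartheta\ZZ$. We claim that $\sa_t(\gamma)\neq0$ implies $n_1\geq kl$. This is clear for $k=0$. For $k\geq1$ the coefficient vanishes for small $t$, by Lemma~\ref{lem-small}. By \eqref{eq-conjugate}, it can change only if $\gamma=\gamma'+k'\gamma_{1,l'}$, where $k'\geq1$, the charge $\gamma'$ has a non-zero coefficient, and $\nu_t(\gamma')=l'\vartheta$. By induction $\gamma'$ satisfies the claim, so $\nu_t(\gamma')>(l-1)\vartheta$. Hence $l'\geq l$, which proves the claim.

When $n_1=kl$, so that $\gamma=\beta+k\gamma_{1,l}$, this argument also forces $l'=l$. These coefficients therefore change only once, at the time $t_*$ with $\nu_{t_*}(\beta)=l\vartheta$. Write $X=X_{\gamma_{1,l}}$, and note that $\langle\beta,\gamma_{1,l}\rangle=-1$. For generic $t>t_*$ we obtain
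\begin{equation}\label{eq-pentagon}
\sum_{k\geq0}\sa_t(\beta+k\gamma_{1,l})X_{\beta+k\gamma_{1,l}}
=\frac{\varepsilon}{y^{-1}-y}\,\frac{f(y^{-2}X)}{f(X)}\,X_\beta.
\end{equation}

For $k\geq2$, the charge $\kappa=k\alpha_1^\vee+\alpha_2^\vee$ is primitive and is not proportional to a coroot. So Proposition~\ref{pro-large} applies to $H=(Y_1)_\kappa$, and the $k$-th coefficient in \eqref{eq-pentagon} vanishes for large $t$. Hence $f(y^{-2}X)/f(X)$ has degree at most $1$. By Proposition~\ref{pro-coefficient}, the linear coefficient of $f$ is $\varepsilon/(y^{-1}-y)$. Therefore
\[
f(y^{-2}X)=(1+\varepsilon y^{-1}X)f(X).
\]
Since $y^{-1}XX_\beta=X_{\beta+\gamma_{1,l}}$, and $D_{\beta+\gamma_{1,l}}$ is Fredholm for $t\neq t_*$, the kernel of this operator has character $\varepsilon$ for generic $t>t_*$. So $\varepsilon=1$. The functional equation becomes $f(X)=(1+yX)f(y^2X)$, whose only solution with constant term $1$ is $E$.
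\end{proof}

\subsection{The kernels}

Parts (1) and (2) of the theorem in the introduction are Theorems~\ref{thm-exotics} and~\ref{thm-walls}. We can now prove part (3).

\begin{theorem}\label{thm-main}
Put $C_Y=\max_i|\alpha_i(Y)|/\alpha_i(\mu)$, let $s_0\geq|\nu_0(\gamma)|+2|\kappa|C_Y$, and define $\Omega$ by \eqref{eq-main}. Then $\sa_Y(\gamma)=\Omega(\gamma)/(y^{-1}-y)$. In particular, if $D_\gamma(Y)$ is Fredholm, then $\operatorname{ch}\Hs_\gamma(Y)=\Omega(\gamma)$.
\end{theorem}
\begin{proof}
For $t\in[0,1]$, factorise the left-hand side of \eqref{eq-main} according to the slope $\nu_{tY}$. Such a factorisation exists and is unique, by induction on $|\kappa|$. Call its coefficients $\tilde\sa_t(\gamma)$. For $t$ near $t_0$, grouping the factors by their slope at $t_0$ gives the factorisation at $t_0$. So the $\tilde\sa_t$ satisfy the identity of Corollary~\ref{cor-KS}, as do the $\sa_{tY}$.

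That identity expresses the change near $t_0$ in the coefficient of $\gamma$ in terms of the coefficients of charges $\gamma'$ with $|\kappa'|<|\kappa|$ and $\nu_{t_0Y}(\gamma')=\nu_{t_0Y}(\gamma)$. Since $|\nu_{tY}-\nu_0|\leq C_Y$, these charges have $|\nu_0(\gamma')|\leq|\nu_0(\gamma)|+2C_Y$, so they also satisfy the hypothesis on $s_0$. By induction on $|\kappa|$, the difference $\sa_{tY}(\gamma)-\tilde\sa_t(\gamma)$ is locally constant in $t$. It vanishes at $t=0$, by Lemma~\ref{lem-small} and Proposition~\ref{pro-dilog}, and hence at $t=1$. The last statement follows from Proposition~\ref{pro-coefficient}.
\end{proof}

The factorisation can be solved in closed form. If $e(\gamma')$ is the coefficient of $X_{\gamma'}$ on the left-hand side of \eqref{eq-main}, then Reineke's inversion formula \cite{Rei03} gives the finite sum
\[
\Omega(\gamma)=(y^{-1}-y)\sum(-1)^{r-1}\,y^{\sum_{a<b}\langle\gamma_a,\gamma_b\rangle}\,e(\gamma_1)\cdots e(\gamma_r).
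\]
It runs over the decompositions $\gamma=\gamma_1+\dots+\gamma_r$ with $\nu_Y(\gamma_1+\dots+\gamma_a)<\nu_Y(\gamma)$ for all $a<r$.

We finish with two examples for $G=\SU(3)$, with roots of square length $2$. We normalise $Y$ by $(\alpha_1^\vee,Y)=0$, and write $[d]=(y^d-y^{-d})/(y-y^{-1})$. In \eqref{eq-conjugate}, a charge $\gamma'$ with $\langle\gamma',\gamma_{1,l}\rangle=-d$ transforms as
\[
X_{\gamma'}\mapsto X_{\gamma'}+[d]\,X_{\gamma'+\gamma_{1,l}}+\frac{[d][d-1]}{[2]}\,X_{\gamma'+2\gamma_{1,l}}+\cdots.
\]

First take $\gamma=(\alpha_1^\vee+\alpha_2^\vee,q\alpha_1)$, with $q>0$. The kernel vanishes for $\nu_Y(\gamma)<q$, and for $\nu_Y(\gamma)>q$ it is the irreducible representation of dimension $q$. This agrees with the explicit solutions on Taub--NUT space \cite{Pop78,GKPY00}.

Now take $\gamma=(2\alpha_1^\vee+\alpha_2^\vee,q\alpha_1)$, with $q>0$, for which the strongly centred moduli space has dimension $8$. The operator is Fredholm whenever $\nu=\nu_Y(\gamma)$ is not an integer, and then
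\[
\operatorname{ch}\Hs_\gamma(Y)=\sum_{\substack{l\in\ZZ\\ q/2\leq l<\min(\nu,q)}}c_l,\qquad
c_l=\begin{cases}[l][l-1]/[2]&\text{if }2l=q,\\ [2q-3l][q-l]&\text{if }2l>q.\end{cases}
\]
For instance, when $q=7$ the kernel has spins $\frac32$ and $\frac12$ for $4<\nu<5$, has spin $\frac32$ for $5<\nu<6$, and vanishes for all other non-integral $\nu$.

\begin{thebibliography}{CDMMS14}

\bibitem[AC79]{AC79} Aharonov, Y. and Casher, A. Ground state of a spin-$1/2$ charged particle in a two-dimensional magnetic field. \emph{Phys. Rev. A} 19 (1979).

\bibitem[AH88]{AH88} Atiyah, M. and Hitchin, N. \emph{The Geometry and Dynamics of Magnetic Monopoles}. Princeton University Press, 1988.

\bibitem[Bie08]{Bie08} Bielawski, R. Monopoles and clusters. \emph{Comm. Math. Phys.} 284 (2008).

\bibitem[Bra02]{Bra02} Braverman, M. Index theorem for equivariant Dirac operators on noncompact manifolds. \emph{K-Theory} 27 (2002).

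\bibitem[BMR18]{BMR18} Brennan, T. D., Moore, G. W. and Royston, A. B. Wall crossing from Dirac zeromodes. arXiv:1805.08783.

\bibitem[CV09]{CV09} Cecotti, S. and Vafa, C. BPS wall crossing and topological strings. arXiv:0910.2615.

\bibitem[CC97]{CC97} Cheeger, J. and Colding, T. H. On the structure of spaces with Ricci curvature bounded below. I. \emph{J. Differential Geom.} 46 (1997).

\bibitem[CDMMS14]{CDMMS14} Chuang, W.-y., Diaconescu, D.-E., Manschot, J., Moore, G. W. and Soibelman, Y. Geometric engineering of (framed) BPS states. \emph{Adv. Theor. Math. Phys.} 18 (2014).

\bibitem[CFKS87]{CFKS87} Cycon, H. L., Froese, R. G., Kirsch, W. and Simon, B. \emph{Schr\"odinger Operators}. Springer, 1987.

\bibitem[DS18]{DS18} Del Zotto, M. and Sen, A. About the absence of exotics and the Coulomb branch formula. \emph{Comm. Math. Phys.} 357 (2018).

\bibitem[DK90]{DK90} Donaldson, S. K. and Kronheimer, P. B. \emph{The Geometry of Four-Manifolds}. Oxford University Press, 1990.

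\bibitem[FKS18]{FKS18} Fritzsch, K., Kottke, C. and Singer, M. Monopoles and the Sen conjecture: Part I. arXiv:1811.00601.

\bibitem[GMN13]{GMN13} Gaiotto, D., Moore, G. W. and Neitzke, A. Framed BPS states. \emph{Adv. Theor. Math. Phys.} 17 (2013).

\bibitem[GKPY00]{GKPY00} Gauntlett, J. P., Kim, N., Park, J. and Yi, P. Monopole dynamics and BPS dyons in $N=2$ super-Yang--Mills theories. \emph{Phys. Rev. D} 61 (2000).

\bibitem[Hit00]{Hit00} Hitchin, N. $L^2$-cohomology of hyperk\"ahler quotients. \emph{Comm. Math. Phys.} 211 (2000).

\bibitem[JT80]{JT80} Jaffe, A. and Taubes, C. \emph{Vortices and Monopoles}. Birkh\"auser, 1980.

\bibitem[KPWY11]{KPWY11} Kim, H., Park, J., Wang, Z. and Yi, P. Ab initio wall-crossing. arXiv:1107.0723.

\bibitem[KS08]{KS08} Kontsevich, M. and Soibelman, Y. Stability structures, motivic Donaldson--Thomas invariants and cluster transformations. arXiv:0811.2435.

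\bibitem[MPS11]{MPS11} Manschot, J., Pioline, B. and Sen, A. Wall crossing from Boltzmann black hole halos. \emph{J. High Energy Phys.} 07 (2011), 059.

\bibitem[Men24]{Men24} Mendizabal, J. A hyper-K\"ahler metric on the moduli spaces of monopoles with arbitrary symmetry breaking. \emph{Ann. Global Anal. Geom.} 66 (2024), 4.

\bibitem[MRV15]{MRV15} Moore, G. W., Royston, A. B. and Van den Bleeken, D. $L^2$-kernels of Dirac-type operators on monopole moduli spaces. arXiv:1512.08923.

\bibitem[Pop78]{Pop78} Pope, C. N. Axial-vector anomalies and the index theorem in charged Schwarzschild and Taub--NUT spaces. \emph{Nuclear Phys. B} 141 (1978).

\bibitem[Rei03]{Rei03} Reineke, M. The Harder--Narasimhan system in quantum groups and cohomology of quiver moduli. \emph{Invent. Math.} 152 (2003).

\bibitem[Sen94]{Sen94} Sen, A. Dyon--monopole bound states, self-dual harmonic forms on the multi-monopole moduli space, and $SL(2,\ZZ)$ invariance in string theory. \emph{Phys. Lett. B} 329 (1994).

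\bibitem[SY00]{SY00} Stern, M. and Yi, P. Counting Yang--Mills dyons with index theorems. \emph{Phys. Rev. D} 62 (2000).

\bibitem[Tau81]{Tau81} Taubes, C. H. The existence of multi-monopole solutions to the non-abelian, Yang--Mills--Higgs equations for arbitrary simple gauge groups. \emph{Comm. Math. Phys.} 80 (1981).

\bibitem[Tau85]{Tau85} Taubes, C. H. Min-max theory for the Yang--Mills--Higgs equations. \emph{Comm. Math. Phys.} 97 (1985).

\end{thebibliography}

\end{document}
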